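\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\ff{\mathbb{F}}
\def\ql{\overline{\mathbb{Q}}_\ell}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\Pic{\mathrm{Pic}}
\def\lcm{\mathrm{lcm}}
\def\dv{\mathrm{div}}

\begin{document}

\title{On Sawin's bound for the sup-norm of newforms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any global function field, with constant field $\ff_q$. We prove that an absolutely cuspidal newform on $GL_2$ over $F$ of cubefree level $N$, whose central character has squarefree conductor, has sup-norm $O(|N|^{\log 2/\log q+\varepsilon})$ times its $L^2$-norm. As $q$ grows the exponent tends to the conjectured value $0$. Sawin's exponent, for $\ff_q(T)$ and squarefree level, tends to $1/4$. We write the values of the form as exponential sums over linear systems and show that the cohomology of these sums lies in a bounded number of degrees.
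\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a finite field $\ff_q$ of characteristic $p$, with function field $F$ and adele ring $\mathbb A_F$. Let $N$ be an effective divisor of degree $n\geq1$ and put $|N|=q^n$. Let $f$ be a cuspidal newform of level $N$ on $GL_2(\mathbb A_F)$ with unitary central character, and let $\|f\|_2$ be its norm for the invariant probability measure on $PGL_2(F)\backslash PGL_2(\mathbb A_F)$. The sup-norm problem in the level aspect asks how large $\|f\|_\infty/\|f\|_2$ can be as $N$ varies. This ratio lies between $1$ and $O(|N|^{1/2+\varepsilon})$, and a folklore conjecture, discussed in \cite{Te}, predicts $O(|N|^{\varepsilon})$.

For the rational function field, Sawin \cite[Theorem 1.1]{Sa} obtained this estimate.

\begin{theorem}
Let $X=\mathbb P^1$ and let $N$ be squarefree. Suppose that the central character of $f$ is trivial on $\ff_q^*\subset F_v^*$ for all $v\mid N$. Then
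$$\|f\|_\infty\ll_{q,\varepsilon}|N|^{\varepsilon}
\left(\frac{2\sqrt q+2}{\sqrt{2\sqrt q+1}}\right)^{n}\|f\|_2 .$$
\end{theorem}

The quantity in parentheses exceeds both $2$ and $q^{1/4}$. Sawin leaves other curves open, because of the complicated geometry of their nilpotent Higgs fields, and notes that his method needs further ideas to pass the exponent $1/4$. For squarefree level and trivial character over $\mathbb Q$, Harcos and Templier \cite{HT} proved the exponent $1/3$, which was extended to number fields in \cite{BHMM}. Khayutin, Nelson and Steiner \cite{KNS} then reached $1/4$ over $\mathbb Q$, and they expect their method to give the same exponent over function fields.

Once the level is not squarefree, the conjecture needs a restriction on the central character. Templier \cite{Te} showed over $\mathbb Q$ that the ratio is at least $N^{1/4-\varepsilon}$ when $N$ is a square and the character has conductor $N$.

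Call $f$ \emph{absolutely cuspidal} if its automorphic representation is not isomorphic to its twist by $(-1)^{\deg\det}$. This excludes only the forms induced from the constant extension $F\ff_{q^2}$. It holds, for example, if some local component is Steinberg. Our result is the following.

\begin{theorem}
Let $X$ be arbitrary and let $N$ be cubefree. Suppose that $f$ is absolutely cuspidal and that its central character has squarefree conductor. Then
$$\|f\|_\infty\ll n^{A}\,2^{n}\,\|f\|_2,$$
where $A$ and the implied constant depend only on $X$.
\end{theorem}

Thus the conjectured bound $O(|N|^\varepsilon)$ holds for these forms over every function field with $q>2^{1/\varepsilon}$. The exponent is below $1/4$ as soon as $q\geq17$, and there is no condition on $p$. We do not remove the factor $2^n$, so for a given $q$ we do not reach every $\varepsilon$. Corollary 4.4 treats the newforms of elliptic curves.

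We begin as Sawin does, by using Drinfeld's Whittaker expansion to write a value of $f$ as an exponential sum over a linear system on $X$. Section 3 shows that the cohomology of this sum vanishes more than $4g+1$ steps above the middle degree. The singular locus that occurs there goes back to Laumon \cite{La1}, and for $\mathbb P^1$ its components correspond to the virtual cusps of \cite{Sa}. Its dimension can be proportional to $n$. The main point is that each large stratum contributes the cohomology of a symmetric power of an irreducible local system, which again has no high degrees. Section 4 bounds the remaining Betti numbers by a method of Katz \cite{Ka2}.

\section{Proof of Theorem 1.2}

Implied constants may depend on $X$, as may the exponent $A$, which can change from line to line. Fix a prime $\ell\neq p$, an isomorphism $\ql\cong\mathbb C$ and a nontrivial additive character $\psi$ of $\ff_q$. Cohomology of $\ell$-adic sheaves is taken over $k=\overline{\ff}_q$.

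After a twist by a character of the degree, the central character of $f$ has finite order. The Langlands correspondence (Drinfeld; see also \cite{Lf}) attaches to $f$ an irreducible middle extension sheaf $\cF$ on $X$ of rank two, weight zero and conductor $N$. It is geometrically irreducible because $f$ is absolutely cuspidal. It is also tame. Indeed, the multiplicity of a point $z$ in $N$ is $2-\dim\cF_z+\mathrm{Swan}_z\cF\leq2$. So $\mathrm{Swan}_z\cF>0$ would force $\dim \cF_z=1$, and then $\det\cF$ would be wild at $z$.

Write $L(s,\cF)=\sum_{D\geq0}\lambda(D)|D|^{-s}$. For a line bundle $\cL$ and a linear form $x$ on $H^0(\cL)$, put
$$W(\cL,x)=\sum_{0\neq \sigma\in H^0(\cL)}\lambda(\dv\,\sigma)\,\psi(x(\sigma)).$$
Fix a nonzero meromorphic differential $\omega$. By the Whittaker expansion (\cite{Dr}; see \cite[\S1.2]{Sa} for any curve and level), we can scale $f$ so that
\begin{equation}\label{e:wh}
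\left|f\begin{pmatrix}a&by\\0&b\end{pmatrix}\right|=q^{-m/2}|W(\cL,x)|,
\end{equation}
where $\cL=\cO(\dv(\omega a/b))$, $m=\deg\cL$ and $x(\sigma)=\mathrm{Res}(\sigma y\omega)$.

\begin{lemma}
With this scaling $\|f\|_2\gg n^{-A}$, and every nonzero value of $|f|$ has the form \eqref{e:wh} with $n+4g\leq m\ll n$.
\end{lemma}

\begin{proof}
By the Rankin--Selberg formula, $\|f\|_2^2$ is a constant depending on $X$ times the residue of $\sum|\lambda(D)|^2|D|^{-s}$ at $s=1$. The Euler factors at $v\mid N$ are at least $1$, so this residue is
$$\gg L^N(1,\mathrm{Ad}\,\cF)\prod_{v\mid N}(1-|v|^{-1}),$$
where $L^N$ omits the factors at $N$. We have $\log L^N(1,\mathrm{Ad}\,\cF)=\sum_r t_r/(rq^{r})$, with $t_r\ll\min(q^r,nq^{r/2})$ by \cite{De}. The logarithms of both factors are therefore $O(\log 2n)$. This proves the first assertion.

View $|f|$ as a function of a rank two bundle $\cE$ together with a line subbundle $R$ of $\cE|_N$. Writing such a point as in \eqref{e:wh} amounts to choosing a line subbundle $\cA\subset\cE$ with $\cA|_N=R$, and then $m=2g-2+\deg\cE-2\deg\cA$. If $\cE$ has a line subbundle $\cB$ with $2\deg\cB-\deg\cE>2g-2+n$, then $H^1(\mathcal{H}om(\cE/\cB,\cB)(-N))=0$. In that case $f$ is constant on the corresponding horocycle and vanishes there by cuspidality. So we may assume that the slopes of $\cE$ are $\frac12\deg\cE+O(n)$.

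Choose $r_0$ with $\sum_{\deg v>r_0}|v|^{-2}<1/2$, and a line bundle $\cA$ of degree $\lfloor\frac12\deg\cE\rfloor-r$, where $r$ is a large constant multiple of $n$. Consider the maps $\cA\to\cE$ that induce a given isomorphism $\cA|_N\to R$ and take given nonzero values at the other places of degree at most $r_0$. By Riemann--Roch there are $q^{2r+O(n)}$ of them. For some constant $C$, the proportion vanishing at a further place $v$ is $|v|^{-2}$ if $\deg v\leq r-Cn$. It is zero if $\deg v>r+Cn$, and at most $q^{-2r+O(n)}$ in between. These proportions add up to at most $1/2+q^{-r+O(n)}<1$. Hence one of the maps vanishes nowhere, and it gives $m=2r+O(1)$.
\end{proof}

Theorem 1.2 is therefore a consequence of the next estimate.

\begin{theorem}
If $\deg\cL=m\geq n+4g$, then $W(\cL,x)\ll m^A2^nq^{m/2}$ for all $x$.
\end{theorem}

For a sheaf $\cG$ on $X$, let $\cG^{(d)}=(\mathrm{sym}_*\cG^{\boxtimes d})^{S_d}$ on the symmetric power $X^{(d)}$. Its stalk at $\sum d_zz$ is $\bigotimes\mathrm{Sym}^{d_z}\cG_z$, and the trace function of $\cF^{(d)}$ is $\lambda$. We need a variant of the vanishing theorem of Deligne used in \cite{Dr}.

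\begin{lemma}
Let $T\subset X(k)$ be finite and $\iota:X-T\to X$ the inclusion. Let $\cG$ be a pure, geometrically irreducible lisse sheaf of rank two on $X-T$, defined over a finite field. Let $\cM$ be a line bundle of degree $c$, and let $\Sigma\subset|\cM|$ consist of the divisors disjoint from $T$. Then
$$H^j_c(\Sigma,\cG^{(c)})=0\quad\text{for }j>c.$$
If $c>\dim H^1(X,\iota_*\cG)$, then also $H^*(|\cM|,(\iota_*\cG)^{(c)})=0$.
\end{lemma}

\begin{proof}
The complex $(\iota_*\cG)^{(c)}[c]$ is pure and perverse. Let $Q$ be its direct image on $\Pic^c$, with perverse cohomology sheaves $Q^i$. Let $\theta$ be the rank one sheaf attached to a finite order character of $\Pic$ over any finite extension of the ground field. By irreducibility and the K\"unneth formula,
$$R\Gamma(\Pic^c,Q\otimes\theta)=\textstyle\bigwedge^cH^1(X,\iota_*\cG\otimes\theta),$$
placed in degree zero. By the decomposition theorem, $Q^i\otimes\theta$ has cohomology only in degree $-i$. By relative hard Lefschetz, $Q^i\cong Q^{-i}$ geometrically \cite[\S5.4]{BBD}. So for $i\neq0$ it has no cohomology at all. All Fourier coefficients of all the trace functions of $Q^i$ then vanish, and $Q^i=0$ by \cite[1.1.2]{La2}. Thus $Q$ is perverse, and $H^j(|\cM|,(\iota_*\cG)^{(c)})=0$ for $j>c$. Twisting by $\theta$ does not change $\dim H^1$, so if $c>\dim H^1$ the same argument gives $Q=0$.

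Stratify $|\cM|-\Sigma$ according to the part of the divisor supported on $T$. By induction on $c$, each stratum has compactly supported cohomology only in degrees at most $c-1$. The excision sequence gives the assertion for $\Sigma$.
\end{proof}

From now on $m\geq n+4g$. Put
$$V=H^0(\cL),\qquad P=|\cL|\cong\mathbb P^{m-g},\qquad K=\cF^{(m)}|_P .$$
Since $\dim H^1(X,\cF)=4g-4+n<m$, Lemma 2.3 gives
\begin{equation}\label{e:zero}
H^*(P,K)=0.
\end{equation}
In particular $W(\cL,0)=0$, and we assume $x\neq0$. Let $\widetilde V\to P$ be the tautological line bundle, which is the blow-up of $V$ at the origin. Write $L_\psi$ for the Artin--Schreier sheaf and set
$$H^j=H^j_c(\widetilde V,K\otimes L_\psi(x)).$$

\begin{theorem}
We have $H^j=0$ for $j>m+3g+2$.
\end{theorem}

\begin{theorem}
We have $H^j=0$ for $j\leq m-g$, and $\dim H^j\ll m^A2^n$ for $j\leq m+3g+2$.
\end{theorem}

By the trace formula and \eqref{e:zero}, $W(\cL,x)$ is the alternating sum of the traces of Frobenius on the $H^j$. The weights of $H^j$ are at most $j$ by \cite{De}. So these two theorems imply Theorem 2.2, and with it Theorem 1.2.

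\section{Proof of Theorem 2.4}

We work over $k$. For a tame character $\chi$ of finite order and a function $\varphi$, let $L_\chi(\varphi)$ be the Kummer sheaf, extended by zero along $\varphi=0$ even when $\chi$ is trivial.

Let $\xi$ be a section of a line bundle on a scheme $Y$. It is a function on the total space $\pi:Y^+\to Y$ of the dual bundle. Let $\jmath$ be the inclusion of $Y^+$ in its completion to a $\mathbb P^1$-bundle, and let $\infty$ be the section at infinity. Put
$$\Theta_\xi(\cG)=\infty^*R\jmath_*(\pi^*\cG\otimes L_\psi(\xi)).$$
This is the cone of $R\pi_!\to R\pi_*$ applied to $\pi^*\cG\otimes L_\psi(\xi)$. We use three properties.

\begin{itemize}
\item[(a)] The triangulated functor $\Theta_\xi$ commutes with smooth pullback, strict localization, finite direct image and tensor product with a lisse sheaf.
\item[(b)] If $\cG$ is a sheaf on a variety $Y$, the support of $\mathcal H^a\Theta_\xi(\cG)$ has dimension at most $\dim Y+1-a$. Hence, for $Z\subset Y$ locally closed, $H^j_c(Z,\Theta_\xi(\cG))=0$ for $j>\dim Y+1+\dim Z$.
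\item[(c)] The stalk $\Theta_\xi(\cG)_y$ is zero if $\xi(y)\neq0$. It is also zero if $Y$ is smooth, $\cG=\bigotimes L_{\chi_i}(\varphi_i)$, and the differentials of $\xi$ and of those $\varphi_i$ that vanish at $y$ are independent at $y$.
\end{itemize}
Here (b) is Artin's theorem for the affine map $\jmath$. By smooth base change and the K\"unneth formula, (c) reduces to the constant sheaf on $\mathbb A^1$ with $\xi$ the coordinate. That case holds because the Fourier transforms with and without supports agree \cite[\S2]{KL}.

By \eqref{e:zero}, the direct image of $K\otimes L_\psi(x)$ under $\widetilde V\to V$ is a sheaf. As $V$ is affine, $H^j(\widetilde V,K\otimes L_\psi(x))=0$ for $j>m-g+1$. It is therefore enough to prove that
\begin{equation}\label{e:goal}
H^j(P,\Theta_x(K))=0\quad\text{for }j>m+3g+1.
\end{equation}

We first describe $\cF^{(d)}$ locally. Write $N=N'+N''$ with $N'\leq N''$ both reduced, and choose a local parameter $t$ at each point $z$. Since $\cF$ is tame and quasi-unipotent, its restriction to the strict henselization at $z$ is an extension of two sheaves of generic rank one. The first is some $L_{\chi'_z}(t)$ if $z\in N'$ and is constant otherwise. The second is some $L_{\chi''_z}(t)$ if $z\in N''$ and is constant otherwise.

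Near $D=\sum d_zz$, the parameters identify $X^{(d)}$ \'etale locally with the space of tuples $(a_z)$ of monic polynomials of degrees $d_z$, with $D$ corresponding to $(t^{d_z})$. On the strict henselization at $D$, the sheaf $\cF^{(d)}$ inherits a filtration with one graded piece $\mu_*\cN$ for each decomposition $D=D_1+D_2$. If $D_1=\sum i_zz$ and $D_2=\sum j_zz$, then $\mu$ is the finite map $(u_z,v_z)\mapsto(u_zv_z)$ on tuples of monic polynomials of degrees $i_z,j_z$, and
\begin{equation}\label{e:piece}
\cN=\bigotimes_{z\in N'}L_{\chi'_z}(u_z(0))\otimes\bigotimes_{z\in N''}L_{\chi''_z}(v_z(0)).
\end{equation}
If $D$ is disjoint from $N$, then $\cN$ is constant and the filtration splits.

Call an effective divisor $h$ \emph{apolar} if $x$ vanishes on $H^0(\cL(-h))$. For $D\in P$ put
$$D^\flat=\gcd\big(D,\lfloor (D+N)/2\rfloor\big),$$
so that $\deg D^\flat\leq(m+n)/2\leq m-2g$.

\begin{lemma}
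If $\Theta_x(K)_D\neq0$, then $D^\flat$ is apolar.
\end{lemma}

\begin{proof}
By (c), $x$ vanishes at $D$. By (a), there is a decomposition $D=D_1+D_2$, with degrees $i$ and $j$, such that $\Theta_x(\cN)$ is nonzero at $(D_1,D_2)$ on the fibre $Y$ of $X^{(i)}\times X^{(j)}\to\Pic^m$ over $\cL$.

Put $J_1=\gcd(D_1,N')$ and $J_2=\gcd(D_2,N'')$. The functions in \eqref{e:piece} that vanish at this point belong to a coordinate system on $X^{(i)}\times X^{(j)}$. They cut out the locus $Z$ of pairs containing $(J_1,J_2)$. The tangent space of $X^{(m)}$ at $D$ is $H^0(\cO(D)/\cO)$, and the image in it of the tangent space of $Z$ is $H^0(\cO(B)/\cO)$, where
$$B=\lcm(D_1-J_1,D_2-J_2).$$
We have $2B\geq D-N$, so $\deg B\geq2g$. Hence $H^0(\cO(B)/\cO)$ maps onto $H^1(\cO)$, with kernel $H^0(\cO(B))/k$.

It follows that $Y$ is smooth at our point and that the functions above remain independent on $Y$. Moreover the tangent space of $Y\cap Z$ has image $H^0(\cO(B))/k$ in that of $P$. By (c), $dx$ vanishes on this image. So $D-B$ is apolar, and $D-B\leq D^\flat$.
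\end{proof}

For a minimal apolar divisor $h$, put $P_h=\{D\in P: h\leq D^\flat\}$ and $I=\gcd(h,N)$. The condition $h\leq D^\flat$ is equivalent to $D\geq2h-I$. So $P_h$, if nonempty, is a linear subspace of dimension at most $c(h)=m-\deg(2h-I)$. By Lemma 3.1, the stalks of $\Theta_x(K)$ vanish outside the union of the $P_h$.

\begin{lemma}
The $P_h$ are pairwise disjoint. All but finitely many of them lie in one closed subset of dimension at most $2g$.
\end{lemma}

\begin{proof}
Let $h\neq h'$ be minimal apolar divisors. Then $\gcd(h,h')$ is not apolar. The sequence
$$0\to\cL(-\lcm(h,h'))\to\cL(-h)\oplus\cL(-h')\to\cL(-\gcd(h,h'))\to0$$
shows that $H^1(\cL(-\lcm(h,h')))\neq0$. Thus $\deg\lcm(h,h')\geq m-2g+2$. No $D^\flat$ has so large a degree, which proves disjointness.

Now fix $I$ and the value $c=c(h)\geq0$. There are finitely many choices. For distinct $h,h'$ with these invariants, the last inequality becomes
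$$\deg\gcd(h-I,h'-I)\leq2g-2-c .$$
If $c>2g-2$, there is therefore at most one $h$. Otherwise the divisors $h-I$ form a constructible family in which no two members share a subdivisor of degree $2g-1-c$. Such a family has dimension at most $2g-1-c$, and the corresponding $P_h$ fill a set of dimension less than $2g$.
\end{proof}

By (b) and Lemma 3.2, the following lemma implies \eqref{e:goal}.

\begin{lemma}
For each $h$ we have $H^j(P_h,\Theta_x(K))=0$ for $j>m+3g+1$.
\end{lemma}

\begin{proof}
Let $T$ be the support of $N+h$, and write $h=\sum_{z\in T}e_zz$. Stratify $P_h$ according to the part $D_0=\sum_{z\in T}d_zz$ of the divisor that is supported on $T$. Note that $d_z\geq e_z$. A stratum is identified with
$$\Sigma=\{C\in|\cL(-D_0)|: C\cap T=\emptyset\}.$$
Put $d=\deg D_0$ and $c=m-d$. If $c<4g$, then $\dim\Sigma<4g$ and (b) gives the required vanishing on $\Sigma$. Assume $c\geq4g$ and $\Sigma\neq\emptyset$. We shall show that $H^j_c(\Sigma,\Theta_x(K))=0$ for $j>m+1$.

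\emph{Coordinates along $\Sigma$.} Since $\deg h\leq m-2g$, the map $V\to H^0(\cL|_h)$ is onto, and $x$ factors through it. By minimality of $h$, the component of $x$ at each $z\in h$ generates the dual of $k[t]/t^{e_z}$ as a module. So we can trivialize $\cL$ near $T$ in such a way that $x(\sigma)=\sum_{z\in h}[t^{e_z-1}]\sigma_z$. Here $\sigma_z$ is the expansion of $\sigma$ at $z$, and the bracket extracts a coefficient.

Let $S$ be the strict henselization of $X^{(d)}$ at $D_0$. Let $Y\subset S\times(X-T)^{(c)}$ be the scheme of pairs whose sum lies in $P$. Its closed fibre over $S$ is $\Sigma$, and we replace $Y$ by a small neighbourhood of $\Sigma$. Then $Y\to P$ is pro-\'etale, and $K$ pulls back to $\cF^{(d)}\boxtimes\cF^{(c)}$. Over $Y$ the universal section has expansions $\sigma_z=a_zw_z$ with $w_z(0)$ invertible. We trivialize the tautological bundle by requiring $w_{z_0}(0)=1$ at one point $z_0\in T$.

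Fix a graded piece $\mu_*\cN$ of $\cF^{(d)}$, with $\mu:S'\to S$, and put $Y'=Y\times_SS'$. The reduced closed fibre of $Y'$ is again $\Sigma$. By (a) it suffices to treat
\begin{equation}\label{e:theta}
\Theta_\xi(\cN\otimes\cF^{(c)})|_\Sigma,\qquad \xi=\sum_{z\in h}[t^{e_z-1}](u_zv_zw_z).
\end{equation}

On the strict henselization at a point of $\Sigma$, the sheaf $\cF^{(c)}$ is a direct sum of direct images of constant sheaves under finite maps $Y''\to Y'$. These maps are obtained by base change from $X^{(c_1)}\times X^{(c_2)}\to X^{(c)}$ with $c_1+c_2=c$. One of $c_1,c_2$ is at least $2g$, so this product is smooth over $\Pic^c$. Therefore
\begin{equation}\label{e:smooth}
\text{each $Y''$ is smooth over $S'$.}
\end{equation}

Suppose that for some $z$ we have $i_z<e_z$ and $j_z<e_z-1$. Then $0<e_z-1-j_z<i_z$, so the coefficient of $t^{e_z-1-j_z}$ in $u_z$ is a coordinate other than $u_z(0)$. Along $\Sigma$ the variation of the $w$'s does not contribute to $d\xi$, because $D_0\geq h$. The partial derivative of $\xi$ with respect to this coordinate is thus $w_z(0)\neq0$. By \eqref{e:smooth} and (c), the complex \eqref{e:theta} is zero. The same holds with $i_z$ and $j_z$ interchanged.

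\emph{Removing the $w_z$.} We may now assume that each $z\in T$ falls under one of three cases. In each we define new monic polynomials $u'_z,v'_z$ of degrees $i_z,j_z$.
\begin{itemize}
\item[(i)] If $j_z\geq e_z$, put $u'_z=u_z$. Obtain $v'_z$ from $v_z$ by replacing its terms of degree less than $e_z$ with those of $v_zw_z$.
\item[(ii)] If $i_z\geq e_z>j_z$, do the same with $u$ and $v$ interchanged.
\item[(iii)] If $i_z=j_z=e_z-1$, then $e_z\geq2$. Write $v_zw_z\equiv\kappa t^{e_z-1}+r \bmod t^{e_z}$ with $\deg r<e_z-1$. Put $v'_z=t^{e_z-1}+r$, and obtain $u'_z$ from $u_z$ by multiplying its constant term by $\kappa$. On $\Sigma$ we have $\kappa=w_z(0)$.
\end{itemize}
In every case $[t^{e_z-1}](u_zv_zw_z)=[t^{e_z-1}](u'_zv'_z)$. The map $\rho=(u',v'):Y'\to\mathbb A^d$ therefore satisfies $\xi=\rho^*\xi_0$, where $\xi_0=\sum_{z\in h}[t^{e_z-1}](u_zv_z)$. It sends $\Sigma$ to the origin. Along $\Sigma$, the differentials of the coefficients of $(u',v')$ are obtained from those of $(u,v)$ by an invertible matrix. So by \eqref{e:smooth} each composite $Y''\to\mathbb A^d$ is smooth, up to strict localization, at the points over $\Sigma$.

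The functions $u'_z(0),v'_z(0)$ are multiples of $u_z(0),v_z(0)$ by units whose restrictions to $\Sigma$ are $1$ or $w_z(0)$. Formula \eqref{e:piece} also defines a sheaf $\cN_0$ on $\mathbb A^d$, and we get $\cN=\rho^*\cN_0\otimes\cT$. Here $\cT$ is lisse of rank one, and
$$\cT|_\Sigma=L_\nu\Big(\prod_{z\in T}w_z(0)^{b_z}\Big)$$
for a tame character $\nu$ of finite order and integers $b_z$. As $w_{z_0}(0)=1$, we may take $\sum b_z=0$. Consider the natural map
$$\rho^*\Theta_{\xi_0}(\cN_0)\otimes\cT\otimes\cF^{(c)}\longrightarrow\Theta_\xi(\cN\otimes\cF^{(c)}).$$
It is an isomorphism at each point of $\Sigma$, as one sees by applying (a) to the finite maps $Y''\to Y'$ and the smooth maps $Y''\to\mathbb A^d$. So \eqref{e:theta} equals $M\otimes(\cT\otimes\cF^{(c)})|_\Sigma$, where $M=\Theta_{\xi_0}(\cN_0)_0$ is a constant complex. By (b), $M$ lies in degrees at most $d+1$.

\emph{Cohomology of the stratum.} Since $\Pic^0(k)$ is divisible, there is a rational function $\varphi$ with $\dv\,\varphi=\sum b_zz+\mathrm{ord}(\nu)B$, for a divisor $B$ that avoids $T$ and the base points of $|\cL(-D_0)|$. The Kummer sheaf $L_\nu(\varphi)$ extends across $B$ to a lisse sheaf $\chi$ of finite order on $X-T$. Up to constants, the $w_z(0)$ are the values on $T$ of a section of $\cL(-D_0)$ with divisor $C$. Weil reciprocity therefore gives $\cT\cong\chi^{(c)}$ on a dense open subset of $\Sigma$, and hence on the smooth variety $\Sigma$.

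Thus $\cT\otimes\cF^{(c)}\cong(\cF\otimes\chi)^{(c)}$ on $\Sigma$. By Lemma 2.3 its compactly supported cohomology lies in degrees at most $c$. That of \eqref{e:theta} then lies in degrees at most $d+1+c=m+1$. This proves the lemma and Theorem 2.4.
\end{proof}

\section{Proof of Theorem 2.5}

Let $H\subset P$ be the hyperplane $x=0$ and let $U=P-H$. Integration along the fibres of $\widetilde V\to P$, followed by \eqref{e:zero}, gives
$$H^j\cong H^{j-2}(H,K)\cong H_c^{j-1}(U,K).$$
Let $U=U_0\supset U_1\supset\cdots$ be successive general affine hyperplane sections. The complex $K|_{U_r}[\dim U_r]$ is perverse, because $K$ is a sheaf, $\cF^{(m)}[m]$ is perverse and $U_r$ is a local complete intersection in $X^{(m)}$. Put
$$b_r^i=\dim H_c^{m-g-r+i}(U_r,K),\qquad \epsilon_r=\sum_i(-1)^ib_r^i .$$
Artin vanishing gives $b_r^i=0$ for $i<0$, which proves the first assertion of the theorem.

We now follow \cite{Ka2}. Deligne's affine weak Lefschetz theorem \cite[3.4.1]{Ka1}, in its dual form, says that $b_r^i\leq b_{r+1}^{i-1}$ for $i\geq1$, with equality for $i\geq2$. Hence
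$$\epsilon_r+\epsilon_{r+1}=b_r^0+(b_{r+1}^0-b_r^1)\geq b_r^0\geq b_0^r=\dim H^{m-g+1+r}.$$
We need this for $r\leq4g+1$ only. Each $U_r$ is the difference of two projective subspaces, so it remains to prove that
\begin{equation}\label{e:chi}
\chi(\Lambda,K)\ll m^A2^n
\end{equation}
for every subspace $\Lambda\subset P$ defined by $s=4g+3$ linear forms, not necessarily independent.

Let $\cF_0$ be the direct sum of the extensions by zero of the constant sheaves on $X-N'$ and $X-N''$. Its stalks have the same dimensions as those of $\cF$.

\begin{lemma}
For every locally closed $Y\subset X^{(m)}$ we have $\chi_c(Y,\cF^{(m)})=\chi_c(Y,\cF_0^{(m)})$.
\end{lemma}

\begin{proof}
We use a theorem of Deligne \cite[\S2]{Il}. Suppose that the reduction modulo $\ell$ of a lisse sheaf on $Y$ is trivialized by an \'etale Galois cover $Y'$, and fix an equivariant compactification of $Y'$. Then $\chi_c$ of the sheaf depends only on the values of its Brauer character at the elements of $p$-power order that fix a point of the compactification.

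We may assume that $Y$ lies in the stratum of divisors $D_0+\sum_{l=1}^re_lz_l$. Here the $e_l$ are fixed, $D_0$ is a fixed divisor supported on $N$, and the $z_l$ are distinct points outside $N$. Let $X'\to X$ be a tame Galois cover with group $\Gamma$, \'etale outside $N$, that trivializes the reduction of $\cF$ on $X-N$. Let $G\subset S_r$ be the stabilizer of $(e_l)$. Up to a universal homeomorphism, the stratum is the quotient of an open subset of $(X')^r$ by a free action of $\Gamma^r\rtimes G$. This cover trivializes the reductions of both sheaves.

Let an element of $p$-power order fix a point of $(X')^r$. Its product of $\Gamma$-components along any cycle has $p$-power order and fixes a point of $X'$, so is trivial by tameness. The element is therefore conjugate into $G$. But $G$ acts by permuting tensor factors, and these have the same dimensions for the two sheaves.
\end{proof}

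By this lemma, $\chi(\Lambda,K)$ is the Euler characteristic of the variety of pairs $(D_1,D_2)$ with $D_1+D_2\in\Lambda$, $D_1\cap N'=\emptyset$ and $D_2\cap N''=\emptyset$. Remove the last two conditions by inclusion and exclusion over $J_1\leq N'$ and $J_2\leq N''$. This gives at most $(m+1)2^n$ terms of the following kind, with $\cM=\cL(-J_1-J_2)$.

\begin{lemma}
Let $\cM$ have degree $i+j\leq m$, and let $x_1,\dots,x_s$ be linear forms on $H^0(\cM)$. Let $Y\subset X^{(i)}\times X^{(j)}$ consist of the pairs whose sum lies in $|\cM|$ and is a zero of all the $x_l$. Then $\chi(Y)\ll m^A$.
\end{lemma}

\begin{proof}
For $\cB\in\Pic^i$ and $\tau\in\mathbb P^{s-1}$, let $\mathrm{rk}(\cB,\tau)$ be the rank of the bilinear form $\sum\tau_lx_l(uv)$ on $H^0(\cB)\times H^0(\cM\cB^{-1})$. Consider the triples $(\dv\,u,\dv\,v,\tau)$ at which the form is nonzero. The fibre over a pair of divisors is empty on $Y$ and is $\mathbb A^{s-1}$ elsewhere. The fibre over $(\cB,\tau)$ has Euler characteristic $\mathrm{rk}(\cB,\tau)$. Both projections are piecewise trivial in the Zariski topology. Integrating against $\chi_c$, we obtain
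$$\chi(Y)=\int_{\Pic^i}h^0(\cB)\,h^0(\cM\cB^{-1})-\int_{\Pic^i\times\mathbb P^{s-1}}\mathrm{rk}(\cB,\tau).$$

Let $\cE_\tau$ be the extension of $\cO$ by $\Omega_X\cM^{-1}$ with class $\sum\tau_lx_l$. The bilinear form is the connecting map for $\cE_\tau\otimes\cB$, so
$$\mathrm{rk}(\cB,\tau)=h^0(\cB)+h^0(\Omega_X\cM^{-1}\cB)-h^0(\cE_\tau\otimes\cB).$$
By Riemann--Roch, both integrands are determined by the three functions on the right, whose values are $O(m)$.

Fix a point $o\in X$. Use it to identify $\Pic^i$ with $\Pic^0$ and to normalize the Poincar\'e bundle, and fix a projective embedding of $\Pic^0\times\mathbb P^{s-1}$. By allowing poles of order $O(m)$ at $o$, we express each of the three functions as the dimension of the kernel of a map $\mathcal V_0\to\mathcal V_1$ of vector bundles of rank $O(m)$. Both bundles are iterated extensions of trivial line bundles and Picard bundles for degree $2g-1$, possibly twisted by $\cO_{\mathbb P^{s-1}}(1)$. These constituents form a bounded family. So $\mathcal V_0$ and $\mathcal V_1^\vee$ have bounded Castelnuovo--Mumford regularity, and a bounded twist makes them globally generated.

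The map then has the same rank at every point as a matrix of forms of bounded degree. Its degeneracy loci are cut out by minors, of degree $O(m)$, in a fixed projective space. As sets, they and their intersections are cut out by a bounded number of forms of degree $O(m)$. By \cite{Ka2}, the Betti numbers of such a set are bounded by a polynomial in the degree. Hence the $O(m^3)$ joint level sets of the three functions have Euler characteristic $O(m^A)$.
\end{proof}

This proves \eqref{e:chi} and Theorem 2.5.

\medskip
{\bf Remark}. The hypotheses on $N$ and on the central character were used only to make $\cF$ tame, and they are equivalent to tameness. The dimensions of the $P_h$ alone would not give Theorem 2.4. The extra cancellation comes from the geometric irreducibility of the twists $\cF\otimes\chi$ in Lemma 3.3.

\begin{cor}
Under the hypotheses of Theorem 1.2, for every line bundle $\cL$ and every linear form $x$ on $H^0(\cL)$,
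$$\sum_{0\neq\sigma\in H^0(\cL)}\lambda(\dv\,\sigma)\,\psi(x(\sigma))\ll n^A2^nq^{\deg\cL/2}.$$
\end{cor}

\begin{proof}
Every pair $(\cL,x)$ occurs in \eqref{e:wh}. With that scaling, Lemma 2.1 and Theorem 2.2 give $\|f\|_\infty\ll n^A2^n$.
\end{proof}

\begin{cor}
Let $p\geq5$, and let $f$ be the newform of an elliptic curve over $F$ with nonconstant $j$-invariant and conductor $N$. Then
$$\|f\|_\infty\ll_{X,\varepsilon}|N|^{\log2/\log q+\varepsilon}\|f\|_2 .$$
\end{cor}

\begin{proof}
The conductor is cubefree since $p\geq5$, and the central character is trivial. The geometric monodromy group is $SL_2$, so $f$ is absolutely cuspidal. Apply Theorem 1.2.
\end{proof}

\begin{thebibliography}{BHMM}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BHMM]{BHMM} V. Blomer, G. Harcos, P. Maga and D. Mili\'cevi\'c, \emph{The sup-norm problem for $GL(2)$ over number fields}, J. Eur. Math. Soc. 22 (2020).

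\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Dr]{Dr} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $GL(2)$}, Amer. J. Math. 105 (1983).

\bibitem[HT]{HT} G. Harcos and N. Templier, \emph{On the sup-norm of Maass cusp forms of large level III}, Math. Ann. 356 (2013).

\bibitem[Il]{Il} L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque 82--83 (1981).

\bibitem[Ka1]{Ka1} N. Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. 6 (1993).

\bibitem[Ka2]{Ka2} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem[KL]{KL} N. Katz and G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

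\bibitem[KNS]{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi 12 (2024); arXiv:2207.12351.

\bibitem[Lf]{Lf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[La1]{La1} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[La2]{La2} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[Sa]{Sa} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\ff_q(T))$ with squarefree level}, Proc. London Math. Soc. 123 (2021); arXiv:1907.08098.

\bibitem[Te]{Te} N. Templier, \emph{Large values of modular forms}, Camb. J. Math. 2 (2014); arXiv:1207.6134.

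\end{thebibliography}

\end{document}
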